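\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\adj}{adj}

\title[Rotating Mixmaster universes]{Invariant Volume in Rotating Mixmaster Universes and Why Matter Does Not Matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Bianchi IX cosmology is a spatially homogeneous solution of Einstein's equations on the three-sphere. Belinskii, Khalatnikov and Lifshitz conjectured that near its singularity matter becomes negligible and the geometry passes through infinitely many Kasner epochs. We prove this for the general model, with a non-diagonal metric and finitely many tilted, rotating perfect fluids satisfying $p=K\rho$, $0\le K<1$. For Lebesgue almost every initial datum, the density parameter tends to zero, the densities blow up, particle horizons form, and the Kasner exponents follow an exact orbit of the Kasner map with Gauss statistics. We also determine the fate of each fluid. Its speed tends to that of light if $K\le 1/3$. If $K>1/3$, it returns arbitrarily close to both rest and the speed of light. The proof uses an invariant volume in the way one is used to exclude Zeno trajectories in impact systems.
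\end{abstract}

\maketitle

\section{Introduction}
The Mixmaster universe is usually pictured as an empty three-sphere with fixed principal axes, which collapses like a point bouncing inside a triangle \cite{Misner,BKL70,DHN}. A universe contains matter, though, and the matter need not be at rest relative to the surfaces of homogeneity. A moving (\emph{tilted}) fluid makes the principal axes tumble, so the metric cannot be kept diagonal. The collapse can also drive the fluid towards the speed of light, which inflates its energy. Belinskii, Khalatnikov and Lifshitz (BKL) conjectured that generically none of this affects the singularity \cite{BKL70,BKL71}; see \cite{UEWE} and \cite[\S1]{LU} for modern formulations. We prove their conjecture for Bianchi IX cosmologies containing finitely many perfect fluids with $p=K\rho$, $0\le K<1$. The task has three parts. For almost every solution we (a) show that matter becomes negligible and horizons form, (b) show that the geometry follows the Kasner map, and (c) find out what happens to the fluids.

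Earlier theorems on the oscillations of Bianchi IX concern diagonal metrics, as in vacuum or with a fluid at rest. There, Ringstr\"om \cite{Ringstrom} proved that generic solutions approach the vacuum solutions of Bianchi types I and II. Solutions following a prescribed orbit of the Kasner map were constructed in \cite{Beguin,LHWG,RT,LRT}, and B\'eguin and Dutilleul \cite{BD} found a set of vacuum solutions of positive measure that follow such orbits. The closest earlier work is that of Brehm \cite{Brehm}, who used a volume form to show that almost every vacuum solution of type VIII or IX has particle horizons. Already for one fluid, the untilted data have codimension three. The tilted models have a classical Hamiltonian description \cite{Ryan,Jantzen}, but we know of no proof of (a), (b) or (c) for them.

We start from an idea of Clark and Bloch \cite{CB}. They test the invariance of a volume $\mu$ across impacts through its flux $i_X\mu$. They then use the invariant volume to show that Zeno trajectories, which must run into the thin set of grazing impacts, form a null set. Related arguments for collisions of point masses are due to Saari \cite{Saari} and to Fleischer and Knauf \cite{FK}. In a Mixmaster universe, infinitely many impacts in finite proper time are the rule. The grazing impacts, here the flat Kasner states, are nevertheless the source of the difficulty. Write $e^{-s/2}$ for the spatial volume. We show that the flux available at time $s$ is only polynomial in $s$, so that almost every solution keeps a polynomial distance from the grazing states.

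This gives (a). By Theorem \ref{th:matter}, the density parameter $\Omega$ is $O(e^{-s^\epsilon})$ for some $\epsilon>0$, every density tends to infinity, and horizons form.

For (b), the tumbling of the axes has to be separated from the impacts. The momentum constraint does this, by keeping the Kasner axes polynomially well conditioned. Theorem \ref{th:kasner} shows that the Kasner exponents follow one exact orbit of the Kasner map, with error $O(e^{-s^\epsilon})$. A second use of the flux shows that the orbit has the statistics predicted in \cite{KLKSS} (Corollary \ref{cor:normal}).

For (c), transitions of the fluid velocity were predicted heuristically in \cite{UEWE,SU}, while rigorous work such as \cite{Beyer} concerns asymptotically Kasner singularities. Theorem \ref{th:tilt} gives a sharp dichotomy. The Lorentz factor tends to infinity if $K\le1/3$, and has lower limit $1$ and upper limit $\infty$ if $K>1/3$.

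\begin{example}[Isotropic collapse]
A closed Friedmann universe is of type IX, has $\Omega\ge1$, and does not oscillate. Some solutions must therefore be excluded.
\end{example}

\begin{example}[Test fluid in a Kasner universe]\label{ex:kasner}
Let a test fluid in $-dt^2+\sum t^{2p_i}(dq^i)^2$ move along the axis with the largest exponent $p_3$. As $t\to0$, it comes to rest if $p_3<K$. If $p_3>K$, it approaches the speed of light and $\Omega$ is of order $t^{1-p_3}$. In the flat case $p_3=1$, matter does not become negligible at all. Since always $p_3\ge2/3$, one might also expect the threshold in (c) to be $2/3$.
\end{example}

Section \ref{sec:prelim} sets up the equations, and Section \ref{sec:volume} constructs and applies the invariant volume. Section \ref{sec:matter} proves (a). Sections \ref{sec:impacts} and \ref{sec:stat} prove (b), and Section \ref{sec:tilt} proves (c). Particular fluids are treated in Section \ref{sec:examples}, and Section \ref{sec:future} lists what remains open.

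\section{Preliminaries}\label{sec:prelim}
This section collects the equations and the bounds that hold for all solutions. Constants $C$ may depend on the solution and change from line to line.

\subsection{Tilted Bianchi IX cosmologies}
Let $\omega^i$ be left-invariant forms on $SU(2)$ with $d\omega^i=-\frac12\epsilon_{ijl}\,\omega^j\wedge\omega^l$. The spacetime metric is
\[
-e^{-s}d\tau^2+g_{ij}(\tau)\,\omega^i\omega^j,\qquad s=-\log\det g .
\]
A prime denotes $d/d\tau$. Put
\[
Y=-g^{-1}g',\qquad h=\tr Y=s',\qquad P=hI-Y .
\]
The matrices $Y$ and $P$ are self-adjoint for $g$, and $\tr P=2h$. The eigenvalues of $Y/h$ are the \emph{Kasner exponents}. We write $|\cdot|$ for norms defined by $g$, and $\|\cdot\|$ for Euclidean norms in the fixed frame.

There are $r\ge1$ non-interacting perfect fluids, labelled by an index $a$ that we often omit. Each has pressure $p=K\rho$ with $K=K_a\in[0,1)$, and density $\rho=\nu^{1+K}>0$. Its four-velocity has spatial part $U$ and Lorentz factor $W=(1+|U|^2)^{1/2}$. Define
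\[
D=e^{-s/2}\nu W,\qquad J=e^{-s/2}(\rho+p)W\,gU,\qquad v=e^{-s/2}U/W .
\]
With $|J|^2=J^Tg^{-1}J$, we have
\begin{equation}\label{eq:U}
|U|\,W^{-K}=\frac{e^{-Ks/2}\,|J|}{(1+K)D^{1+K}} .
\end{equation}
The left side increases from $0$ to $\infty$ with $|U|$, and $(g,D,J)$ determine the fluid smoothly. The total energy density and stress are
\[
E=\sum_a\big(\rho+(\rho+p)|U|^2\big),\qquad S=\sum_a\big(pI+(\rho+p)U(gU)^T\big),
\]
so $0\le S\le E$. Let
\[
Q=\tfrac12(h^2-\tr Y^2),\qquad V=2\tr g^2-(\tr g)^2,\qquad F=4e^{-s}E .
\]
In units with $8\pi G=1$, the Einstein--Euler equations (cf.\ \cite{Jantzen}) say that each $D_a$ is constant and
\begin{equation}\label{eq:evol}
g'=-gY,\qquad P'=2g(\tr g-2g)-2e^{-s}(E-S),\qquad J_a'=J_a\times v_a,
\end{equation}
subject to the constraints
\begin{equation}\label{eq:constr}
Q=V+F,\qquad P^i{}_j-P^j{}_i=-2\epsilon_{ijl}\sum_aJ_{a,l}.
\end{equation}
In particular, each $\|J_a\|$ is constant. The density parameter is $\Omega=3F/h^2$.

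Data with $h=0$ form a null set, and the equations are reversible. We therefore assume $h>0$ initially, which covers both a big bang and a big crunch. ``Almost every'' refers to the Lebesgue class on the constraint manifold. By Fubini's theorem we may fix the $D_a$.

\subsection{The principal frame}
Let $N_i=e^{-x_i}$ be the eigenvalues of $g$, with $x_1\le x_2\le x_3$, and put
\[
w=x_1+x_2=s-x_3 .
\]
The constraints can be solved for the momentum of the first fluid and for $h$. Hence $g$ is among the coordinates of the constraint manifold, and the states with a repeated $N_i$ have codimension at least two. Almost no solution meets them, and we discard those that do.

Let $O\in SO(3)$ be an eigenframe of $g$. From now on, $J_{a,i}$ denotes components in this frame. Scaling its vectors to unit length for $g$ gives the \emph{principal frame}. In it $Y$ is symmetric, with diagonal entries $y_i$ and off-diagonal entries $Y_{ij}$. Put $P_i=h-y_i$. For $\{i,j,l\}=\{1,2,3\}$, the second constraint gives
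\begin{equation}\label{eq:off}
|Y_{ij}|=\frac{\big|\sum_aJ_{a,l}\big|}{\sinh(|x_i-x_j|/2)} .
\end{equation}
First order perturbation theory for the eigenprojections of $g$ turns \eqref{eq:evol} into $x_i'=y_i$ and
\begin{equation}\label{eq:Pi}
P_i'=2N_i(N_j+N_l-N_i)-2e^{-s}(E-S)_{ii}-\sum_{m\ne i}Y_{im}^2\coth\frac{x_i-x_m}{2}.
\end{equation}

For each fluid $\nu\le De^{s/2}$, and the $i$-th principal component of $e^{-s}(\rho+p)WU$ is $J_{a,i}e^{(x_i-s)/2}$. Also
\[
E-S=\sum_a\Big((\rho-p)I+(\rho+p)\big(|U|^2I-U(gU)^T\big)\Big).
\]
With $\kappa=\min_a(1-K_a)/2$, it follows that
\begin{equation}\label{eq:matterbd}
\begin{gathered}
F\le C(e^{-\kappa s}+e^{-w/2}),\qquad \|v_a\|\le e^{-w/2},\\
0\le e^{-s}(E-S)_{33}\le C(e^{-\kappa s}+e^{(x_2-s)/2}).
\end{gathered}
\end{equation}

\subsection{Existence up to the singularity}
The monotonicity properties below are of a classical kind, cf.\ \cite{LW,Ringstrom}.

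\begin{lemma}\label{le:apriori}
The solution exists for all later $\tau$, and $s\to\infty$ in finite proper time. The function $h^2+9e^{-2s/3}$ is nonincreasing, and for large $s$
\[
0<h\le C,\qquad |Y|\le Ch,\qquad |x_i|\le Cs,\qquad N_1\le4N_2+C .
\]
\end{lemma}

\begin{proof}
Schur's inequality for the numbers $N_i^{2/3}$, followed by the inequality of the means, gives
\begin{equation}\label{eq:V}
V=\sum N_i^2-2\sum_{i<j}N_iN_j\ge-3e^{-2s/3}.
\end{equation}
The trace of \eqref{eq:evol} is $h'=-V-e^{-s}\tr(E-S)\le3e^{-2s/3}$. This gives the monotonicity while $h>0$. If $Y_0$ is the trace-free part of $Y$, then $Q=h^2/3-\frac12\tr Y_0^2$, and so
\[
(he^{s/3})'=e^{s/3}\big(\tfrac12\tr Y_0^2+e^{-s}(E+\tr S)\big)\ge0 .
\]
Thus $e^{-s/3}/C\le h\le C$. The first constraint and \eqref{eq:V} give $|Y|\le Ch$, so $|dx_i/ds|\le C$. All variables stay in a compact set while $s$ is bounded, so $s\to\infty$ and $\tau\to\infty$. The proper time $\int e^{-s/2}\,ds/h$ is finite. The last bound follows from $(N_1-N_2-N_3)^2-4N_2N_3=V\le h^2/3$.
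\end{proof}

\subsection{The Kasner map}
For $u>1$ and $|y|\le u$, put
\[
\mathbf p(u,y)=\frac{(y,\;1-y,\;u^2-y)}{1+u^2-y}.
\]
The triple $\mathbf p(u,-u)$ consists of the exponents of the vacuum Kasner solution with parameter $u$. As $y$ runs from $-u$ to $u$, the triple follows a vacuum Bianchi II solution. It ends at the Kasner solution whose parameter is given by the \emph{Kasner map}
\[
u\mapsto u-1\quad(u>2),\qquad u\mapsto\frac1{u-1}\quad(1<u<2).
\]
An \emph{era} ends whenever the second rule is used. The lengths of the eras are the partial quotients of $u$.

\section{Invariant volume in the Einstein--Euler system}\label{sec:volume}
Let $X$ be the vector field \eqref{eq:evol} on the part of the constraint manifold where $h>0$, and let $\Sigma_k=\{s=k\}$. A solution that crosses $\Sigma_k$ crosses each later slice exactly once.

\begin{proposition}\label{pr:flux}
The flow preserves a volume form $\mu$. Up to a constant independent of $k$, the flux $i_X\mu$ on $\Sigma_k$ is
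\begin{equation}\label{eq:flux}
dx_1\,dx_2\;d(P_2-P_3)\;d(P_2+P_3-2P_1)\;dO\,\prod_ad^3J_a ,
\end{equation}
where $dO$ is Haar measure. The maps between slices preserve it.
\end{proposition}

\begin{proof}
Put $\eta=(\rho+p)/\nu$. One fluid contributes $(D^2\eta^2+|J|^2)^{1/2}-e^{-s/2}p$ to $e^{-s/2}E$. When this is differentiated at fixed $D$, the terms in $d\eta$ cancel, because $dp=\nu\,d\eta$. What remains gives
\[
dF=2e^{-s}\tr\big((E-S)g^{-1}dg\big)+4\sum_av_a\cdot dJ_a .
\]
Let $\pi=Pg^{-1}$, a symmetric matrix, and let $H=Q-V-F$. Then \eqref{eq:evol} reads
\[
g'=-\partial_\pi H,\qquad\pi'=\partial_gH,\qquad J_a'=\tfrac14J_a\times\partial_{J_a}F .
\]
This system is divergence free and conserves $H$. Since $e^{-s}(S-S^T)=\sum(v_aJ_a^T-J_av_a^T)$, it also conserves the difference $\mathcal C$ of the two sides of the second constraint. So $\mu=\delta(H)\delta(\mathcal C)\,dg\,d\pi\prod d^3J_a$ is invariant.

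In the eigenframe, $dg$ is a constant times $\prod N_i\prod_{i<j}|N_i-N_j|\,dx\,dO$. Also $P_i=N_i\pi_{ii}$ and $P^i{}_j-P^j{}_i=(N_j-N_i)\pi_{ij}$. The Jacobians cancel, so $\mu$ is a constant times $\delta(H)\,dx\,dP_1dP_2dP_3\,dO\prod d^3J_a$. Adding $tI$ to $P$ changes $H$ at the rate $h$. The resulting factor $1/h$ cancels the factor $s'=h$ in the flux. The variables in \eqref{eq:flux} determine $h>0$, so they are coordinates on $\Sigma_k$. Finally, $i_X\mu$ is closed and annihilates $X$, so the maps between slices preserve it.
\end{proof}

\begin{remark}
The last assertion plays the role of the ``energy condition'' of \cite{CB}. It lets us measure a set of solutions on whichever slice is convenient.
\end{remark}

\begin{theorem}\label{th:avoid}
For almost every solution and every integer $L$, each of the following occurs on only finitely many slices $\Sigma_k$, $k\in\mathbb N$:
\begin{enumerate}
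\item[(i)] $P$ has an eigenvalue smaller than $k^{-24}$;
\item[(ii)] $|J_{a,3}|\le k^{-4}$ for some $a$;
\item[(iii)] $x_3-x_1\le k^{1/4}$ and $|Y|\le L/k$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{le:apriori}, it suffices to fix a large $L$ and consider the solutions that cross $\Sigma_L$ and satisfy
\begin{equation}\label{eq:L}
|Y|\le L,\qquad|x_i|\le Lk,\qquad\|J_a\|\le L
\end{equation}
on every $\Sigma_k$ with $k\ge L$. By \eqref{eq:flux}, the states satisfying \eqref{eq:L} and (ii) have flux $O(k^{-2})$. Those satisfying \eqref{eq:L} and (iii) have flux $O(k^{-3/2})$.

For (i), let $\lambda_1\le\lambda_2\le\lambda_3$ be the eigenvalues of $P$. By \eqref{eq:constr} and \eqref{eq:V},
\[
\lambda_1(4h-3\lambda_1)-(\lambda_2-\lambda_3)^2=4Q\ge-12e^{-2k/3}.
\]
So (i) implies that the discriminant $\prod_{i<j}(\lambda_i-\lambda_j)^2$ is $O(k^{-24})$. Fix $x$, $O$ and the $J_a$. This fixes the off-diagonal entries of $P$, and the discriminant does not depend on the trace. Along a line of diagonal parts with direction $(1,0,-1)$, it is a polynomial of degree six with leading coefficient $4$. It can be $O(k^{-24})$ only within $O(k^{-4})$ of a complex root. Hence the flux in case (i) is $O(k^{-2})$.

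All three bounds are summable, and the Borel--Cantelli lemma applies on $\Sigma_L$.
\end{proof}

\begin{definition}
A solution is \emph{typical} if it satisfies the conclusion of Theorem \ref{th:avoid}.
\end{definition}

From now on the solution is typical and $s$ is large.

\section{The matter issue in typical solutions}\label{sec:matter}
By \eqref{eq:matterbd}, matter is small once $w$ is large. Theorem \ref{th:avoid} only bounds $w'=P_3$ below by a negative power of $s$, which does not by itself make $w$ grow. The additional fact we need is that $P_3$ is frozen while $w$ is small.

\begin{lemma}\label{le:w}
We have $h\ge s^{-24}$ and $w\ge s^\theta$, where $\theta=1/26$.
\end{lemma}

\begin{proof}
On $\Sigma_k$ we have $h\ge\frac32k^{-24}$. The monotonicity in Lemma \ref{le:apriori} then gives the first bound.

Suppose $w\le2s/5$. By Lemma \ref{le:apriori}, either $x_1\ge-C$ or $x_2\le x_1+C$. In both cases $x_2\le2s/5+C$. Hence $x_3-x_2\ge s/5-C$ and $N_1N_3=e^{x_2-s}\le Ce^{-3s/5}$. Now \eqref{eq:off}, \eqref{eq:Pi} and \eqref{eq:matterbd} give a $c>0$ such that
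\begin{equation}\label{eq:frozen}
|dP_3/ds|\le Ce^{-cs}\qquad\text{whenever }w\le2s/5 .
\end{equation}
On $\Sigma_k$ we have $P_3\ge k^{-24}$. Comparing with the preceding integer slice, we find $w'=P_3>0$ whenever $w\le s/3$.

Assume that $w(s_*)<s_*^\theta$ for some large $s_*$, and let $k=\lceil3s_*^\theta\rceil$. On $[k,s_*]$, the function $w$ is increasing wherever $w\le s_*^\theta$. Going backwards from $s_*$, it therefore stays below $s_*^\theta$. By \eqref{eq:frozen}, $P_3\ge\frac12k^{-24}$ on this whole interval. As $h\le C$ and $w(k)\ge-Ck$,
\[
w(s_*)\ge-Ck+\frac{(s_*-k)k^{-24}}{C}\ge\frac{s_*^{2\theta}}{C}-Cs_*^\theta>s_*^\theta ,
\]
a contradiction.
\end{proof}

\begin{definition}
A quantity is \emph{negligible} if it is $O(e^{-s^\epsilon})$ for some $\epsilon>0$. We write $f_1\approx f_2$ if $f_1-f_2$ is negligible.
\end{definition}

Negligible quantities remain so after taking roots or multiplying by powers of $s$. Since $d\tau\le s^{24}ds$, they also remain so after integration from the current time to infinity. By Lemma \ref{le:w}, the quantities $N_1N_2$, $N_2$, $N_3$ and $F$ are negligible. Moreover $N_1\le C$ and $V\approx N_1^2$.

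\begin{theorem}\label{th:matter}
For almost every solution:
\begin{enumerate}
\item[(i)] the density parameter $\Omega$ is negligible;
\item[(ii)] $\rho_a\to\infty$ for every fluid;
\item[(iii)] from time $s$ onwards, the spatial projection of any causal curve has negligible length in the metric $\sum(\omega^i)^2$. In particular, particle horizons form.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), $\Omega=3F/h^2\le3s^{48}F$. For (ii), $|J|\le Ce^{x_3/2}$ and \eqref{eq:U} give $W^{1-K}\le C(1+e^{(x_3-Ks)/2})$. Hence
\[
\nu=De^{s/2}/W\ge C^{-1}\min\{e^{s/2},\,e^{w/(2-2K)}\}\to\infty .
\]
For (iii), a causal curve has speed at most $e^{(x_3-s)/2}=e^{-w/2}$ in the fixed metric.
\end{proof}

We can now extend Theorem \ref{th:avoid}(i) from the integer slices to all times.

\begin{lemma}\label{le:P}
We have $P'=-2g^2+R$ with $|R|+\|R\|\approx0$. Over any interval, the ordered eigenvalues of $P$ change by at most $\int|P'|\,d\tau$. They are all at least $\frac12s^{-24}$.
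\end{lemma}

\begin{proof}
Here $R=2g(\tr g-g)-2e^{-s}(E-S)$. The first term is $O(N_1N_2)$ in both norms. The second is $O(F)$ in the norm of $g$. In the fixed frame it is a multiple of $I$ of size $O(F)$ plus $2\sum v_aJ_a^T$, so it is negligible by \eqref{eq:matterbd}.

A frame transported by $e'=\frac12Ye$ stays orthonormal for $g$. Since $Y$ commutes with $P$, the symmetric matrix of $P$ in this frame has as its derivative the matrix of $P'$. Weyl's inequalities give the second claim. As $-2g^2\le0$, they also show that the eigenvalues increase by at most a negligible amount. Comparison with the next integer slice gives the lower bound.
\end{proof}

\section{Kasner impacts}\label{sec:impacts}
We now show that a typical solution behaves as an impact system. It alternates between flights, where $N_1$ is negligible, and collisions with the wall $N_1^2$. The reset map is Euclid's algorithm.

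\subsection{Flights}
The principal axes tumble during a flight, so we measure the metric along the eigenvectors of $P$. For a simple eigenvalue $\lambda$, choose vectors $\ell$ and $\xi$ with
\[
P^T\ell=\lambda\ell,\qquad P\xi=\lambda\xi,\qquad\|\ell\|=1,\qquad\ell\cdot\xi=1 .
\]
We call $z=-\log(\xi^Tg\xi)$ the \emph{position} of $\lambda$.

\begin{lemma}\label{le:z}
Suppose $\lambda$ is at distance at least $\delta\in(0,\frac12]$ from the other eigenvalues.
\begin{enumerate}
\item[(i)] $|z'-(h-\lambda)|\le C\delta^{-6}\|P'\|$.
\item[(ii)] $e^{-z}=\sum N_i\hat\xi_i^2$, where $\hat\xi_i$ are the principal components of $\xi/|\xi|$. In particular $x_1\le z\le x_3$.
\item[(iii)] If all three eigenvalues are $\delta$-separated, their positions, in increasing order, differ from $x_1,x_2,x_3$ by $O(\log(1/\delta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The skew part of $P$ is bounded by \eqref{eq:constr}. The bounded quantity $\tr P^2$ is the squared Frobenius norm of the symmetric part minus that of the skew part. So $\|P\|\le C$. The eigenprojection is
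\[
\Pi=\xi\ell^T=\frac{\adj(\lambda I-P)}{\tr\adj(\lambda I-P)},
\]
and the denominator has modulus at least $\delta^2$. Together with $\lambda'=\tr(\Pi P')$, this gives $\|\xi\|=\|\Pi\|\le C\delta^{-2}$ and $\|\Pi'\|\le C\delta^{-6}\|P'\|$.

Since $gP$ is symmetric, $g\xi=e^{-z}\ell$. Therefore
\[
(e^{-z})'=e^{-z}\big(\lambda-h+2\ell\cdot\xi'\big).
\]
From $\xi=\Pi\ell$ we get $\ell\cdot\xi'=\ell^T\Pi'\ell$, which proves (i). Also $e^{-z}=\xi^Tg^2\xi/\xi^Tg\xi$, which is (ii). For (iii), write $g=\sum e^{-z_i}\ell_i\ell_i^T$. The matrix with columns $\ell_i$ is bounded, and its inverse has rows $\xi_i^T$. The min-max principle finishes the proof.
\end{proof}

\subsection{Collisions}
When $x_1\le w/4$, let $\alpha^2\le\beta^2$ be the eigenvalues of the lower right $2\times2$ block of $P$ in the principal frame, with $\alpha,\beta>0$. By Lemma \ref{le:P} and interlacing, $\alpha^2\ge\frac12s^{-24}$.

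\begin{lemma}\label{le:wall}
On an interval where $x_1\le w/4$, we have $Y_{12}\approx Y_{13}\approx0$ and
\[
y_1'\approx N_1^2,\qquad y_1^2+N_1^2\approx\alpha^2\beta^2,\qquad\spec P\approx\{\alpha^2+\beta^2-2y_1,\ \alpha^2,\ \beta^2\}.
\]
The changes of $\alpha$ and $\beta$ are negligible in terms of the initial value of $s$.
\end{lemma}

\begin{proof}
Here $x_2-x_1\ge w/2$, so $Y_{12}$ and $Y_{13}$ are negligible by \eqref{eq:off}. Since $2y_1=P_2+P_3-P_1$, this gives the spectrum. By \eqref{eq:Pi}, $P_1'\approx-2N_1^2$ and $(P_2+P_3)'\approx0$, because the terms in $Y_{23}$ cancel. Hence $y_1'\approx N_1^2$ and $(y_1^2+N_1^2)'\approx0$. The identity
\[
Q=\alpha^2\beta^2-y_1^2-Y_{12}^2-Y_{13}^2
\]
and the first constraint give the second formula. So both the trace and the determinant of the block are constant up to negligible errors.
\end{proof}

An \emph{impact} is a time at which $x_1\le w/4$ and $y_1=0$.

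\begin{proposition}\label{pr:cycle}
There is a sequence of impacts $\tau_n\to\infty$ with the following properties. Let $s_n$, $\alpha_n$, $\beta_n$ be the values at $\tau_n$, let $\sigma_n=s_n^{\theta/2}$, and measure all errors in terms of $s_n$.
\begin{enumerate}
\item[(i)] $s_n+1\le s_{n+1}\le s_n^C$ and $\beta_n-\alpha_n\ge s_n^{-C}$.
\item[(ii)] There are times $\tau_n<\tau_n^+<\tau_{n+1}^-<\tau_{n+1}$ such that $x_1\ge\sigma_n$ on the flight $[\tau_n^+,\tau_{n+1}^-]$ and $x_1\le\sigma_n$ on the other two intervals. Those two have lengths $O(\sigma_n/\alpha_n\beta_n)$ and $O(\sigma_n/\alpha_{n+1}\beta_{n+1})$.
\item[(iii)] During the flight, $P'\approx0$ in both norms and
\[
\spec P\approx\{(\beta_n-\alpha_n)^2,\ \alpha_n^2,\ \beta_n^2\}.
\]
\item[(iv)] $(\alpha_{n+1},\beta_{n+1})\approx(\alpha_n,\beta_n-\alpha_n)$ up to order, and $y_1(\tau_{n+1}^-)\approx-\alpha_{n+1}\beta_{n+1}$.
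\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\tau_n$ is a late impact, and drop the index from $\alpha_n,\beta_n,\sigma_n$. At later times, $x_1\le\sigma$ implies $x_1\le w/4$, so that Lemma \ref{le:wall} applies.

\emph{Departure.} Put $b=\alpha\beta\ge\frac12s_n^{-24}$. At $\tau_n$ we have $N_1\approx b$, so $-C\le x_1\le C\log s_n$. While $x_1\le\sigma$, we have $y_1'\ge b^2/2$ whenever $|y_1|\le b/2$. So $y_1$ reaches $b/2$ within time $1/b$ and then stays above it. Thus $x_1$ reaches $\sigma$ at a time $\tau_n^+\le\tau_n+C\sigma/b$. Since $|dx_1/ds|\le C$, the value of $s$ has increased by more than $1$. At $\tau_n^+$, $N_1$ is negligible, so $y_1\approx b$ and the spectrum is as in (iii). Lemma \ref{le:P} then gives $\beta-\alpha\ge s_n^{-C}$.

\emph{Flight.} While $x_1\ge\sigma$, $P'$ is negligible in both norms. The spectrum therefore stays as in (iii) for any time polynomial in $s_n$. The eigenvalues of $Y=hI-P$ are then, up to negligible errors,
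\begin{equation}\label{eq:rates}
\alpha\beta,\qquad\beta(\beta-\alpha),\qquad-\alpha(\beta-\alpha),
\end{equation}
in the order of (iii). The top eigenvalue of $P$ is $s_n^{-C}$-separated from the others. By Lemma \ref{le:z}, its position starts below $s_n^C$, decreases at a rate at least $s_n^{-C}$, and bounds $x_1$ from above. Hence $x_1$ first returns to $\sigma$ at a time $\tau_{n+1}^-\le\tau_n+s_n^C$.

\emph{Arrival.} At that time $y_1\le0$. By Lemma \ref{le:wall}, $y_1$ is negligibly close to one of the numbers \eqref{eq:rates}. So $y_1\approx-\tilde b$, where $\tilde b=\alpha(\beta-\alpha)$, and the block has eigenvalues $\alpha^2$ and $(\beta-\alpha)^2$ up to negligible errors. Since $x_1\ge-C$, the velocity $y_1$ must reach $-\tilde b/2$ within time $C\sigma/\tilde b$. As in the departure, it then reaches $0$ within time $1/\tilde b$. This is the impact $\tau_{n+1}$, and (i)--(iv) follow.

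It remains to find one late impact. Start at any late time and put $\sigma=s^{\theta/2}$. If $x_1\le\sigma$ and $y_1\le0$, the arrival argument gives an impact. If $x_1\le\sigma$ and $y_1>0$, the departure argument leads to a flight. If $x_1>\sigma$, then
\[
4\lambda_1\lambda_2-(\lambda_3-\lambda_1-\lambda_2)^2=4Q\approx0
\]
for the ordered eigenvalues of $P$. With Lemma \ref{le:P}, this gives $\sqrt{\lambda_3}\approx\sqrt{\lambda_1}+\sqrt{\lambda_2}$. The spectrum thus has the form in (iii), and the flight and arrival arguments apply.
\end{proof}

\subsection{An exact orbit}
Euclid's algorithm amplifies errors, but only polynomially in $s$.

\begin{theorem}\label{th:kasner}
For almost every solution there are an infinite orbit $(\bar u_n)$ of the Kasner map and times $\tau_n^-\to\infty$ with the following property. Up to order and negligible errors, the Kasner exponents equal $\mathbf p(\bar u_n,-\bar u_n)$ at $\tau_n^-$, and they lie on the curve $\{\mathbf p(\bar u_n,y):|y|\le\bar u_n\}$ throughout $[\tau_n^-,\tau_{n+1}^-]$. Moreover, $h\to0$.
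\end{theorem}

\begin{proof}
Let $q_n=(\alpha_n,\beta_n)^T$. By Proposition \ref{pr:cycle}, $q_{n+1}=L_nq_n+\delta_n$, where $\delta_n$ is negligible and
\[
L_n^{-1}=\begin{pmatrix}1&0\\1&1\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}0&1\\1&1\end{pmatrix}.
\]
The matrix $G_n=L_1^{-1}\cdots L_{n-1}^{-1}$ has nonnegative integer entries and determinant $\pm1$. Both entries of $q_n$ exceed $s_n^{-24}$, so $\|G_n\|\le Cs_n^{24}\|G_nq_n\|$. From $G_{n+1}q_{n+1}=G_nq_n+G_{n+1}\delta_n$ we obtain
\[
\|G_{n+1}q_{n+1}\|\le(1+Cs_n^{24}\|\delta_n\|)\,\|G_nq_n\| .
\]
Since $s_{n+1}\ge s_n+1$, the product of these factors converges. Hence
\begin{equation}\label{eq:G}
\|G_n^{-1}\|=\|G_n\|\le Cs_n^{24},
\end{equation}
and $G_nq_n$ converges to some $\bar q$ with an error negligible in $s_n$.

Put $\bar q_n=G_n^{-1}\bar q=(\bar\alpha_n,\bar\beta_n)^T$. Then $\bar q_n\approx q_n$, and $\bar q_{n+1}=L_n\bar q_n$ exactly. For large $n$ we have $0<\bar\alpha_n<\bar\beta_n$. After discarding finitely many terms, $\bar u_n=\bar\beta_n/\bar\alpha_n$ is therefore an infinite orbit of the Kasner map. Euclid's algorithm does not terminate on $\bar q_n$, so $\bar q_n\to0$.

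On $[\tau_n^-,\tau_{n+1}^-]$, Lemma \ref{le:wall} and Proposition \ref{pr:cycle} give
\[
\spec Y\approx\{y,\ \alpha_n^2-y,\ \beta_n^2-y\}
\]
for some $|y|\le\alpha_n\beta_n$, with $y=-\alpha_n\beta_n$ at $\tau_n^-$. This proves $h\to0$. Dividing by $h\ge s^{-24}$ proves the rest. Errors negligible in $s_{n-1}$ are negligible in the current $s$, by Proposition \ref{pr:cycle}(i).
\end{proof}

\section{Statistical distribution of the eras}\label{sec:stat}
Theorem \ref{th:kasner} leaves open which orbits occur. The state on a slice determines $\bar u_n$ up to a negligible error, while the flux is only polynomial. So $\bar u_n$ cannot concentrate on a thin set.

\begin{theorem}\label{th:thin}
Let $Z\subset(1,\infty)$ have Hausdorff dimension less than one. For almost every solution, no $\bar u_n$ lies in $Z$.
\end{theorem}

\begin{proof}
By taking countable unions and relabelling, it suffices to consider the condition $\bar u_1\in Z$ on a set of solutions for which $s_1$ is bounded and all constants above, including $\epsilon$ and the $L$ of \eqref{eq:L}, are uniform. Let $\mathcal I$ be an interval of small length $\delta$, and put $\Lambda=(\log(1/\delta))^{1/\epsilon}$. We claim that the solutions with $\bar u_1\in\mathcal I$ have outer flux at most $\Lambda^C\delta$.

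For such a solution, take the first $n$ with $s_n\ge\Lambda$. Then $s_n\le\Lambda^C$, and errors negligible in $s_n$ are $O(\delta)$. By \eqref{eq:G}, there are at most $\Lambda^C$ possible matrices $G_n$. Each confines the direction of $\bar q_n$, and hence that of $q_n$, to an arc of length $\Lambda^C\delta$. Consider
\[
\phi(q_n)=\frac{4\alpha_n\beta_n-\alpha_n^2-\beta_n^2}{\beta_n^2-\alpha_n^2},
\]
which depends only on that direction. Since $\beta_n/\alpha_n-1\ge\Lambda^{-C}$, it is confined to an interval of length $\Lambda^C\delta$.

The part of $[\tau_n,\tau_n^+]$ where $x_1\ge\sigma_n/2$ meets an integer slice $\Sigma_k$ with $k\le\Lambda^C$, because $|dx_1/ds|\le C$. There $y_1\approx\alpha_n\beta_n$, and so
\[
P_2+P_3-2P_1=\phi(q_n)\sqrt{(P_2-P_3)^2+4Y_{23}^2}+O(\Lambda^C\delta).
\]
Fix $G_n$, $k$, and all the coordinates in \eqref{eq:flux} other than $P_2+P_3-2P_1$. By \eqref{eq:off}, this fixes the square root. The remaining coordinate then lies in an interval of length $\Lambda^C\delta$. Integrating and summing over $G_n$ and $k$ proves the claim.

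For some $d<1$, the set $Z$ can be covered by intervals with $\sum\delta^d$ arbitrarily small. Since $\Lambda^C\delta\le\delta^d$ for small $\delta$, the theorem follows.
\end{proof}

We use the following result of Kifer, Peres and Weiss \cite{KPW}. Fix a finite block of positive integers and a number $\eta>0$. Consider the numbers for which the frequency of the block among the first $N$ partial quotients differs from its Gauss measure by more than $\eta$ for infinitely many $N$. This set has Hausdorff dimension less than one. A countable union over blocks and over $\eta$ gives the following.

\begin{corollary}\label{cor:normal}
For almost every solution, each finite block of era lengths occurs with the frequency given by the Gauss measure. In particular, eras of length $m$ have frequency $\log_2\frac{(m+1)^2}{m(m+2)}$.
\end{corollary}

\section{The tilt}\label{sec:tilt}
We shall see that the speed of a fluid is governed by $x_3-Ks$. The ratio $x_3/s$ is at least $1/3$, with equality when the metric is round. We first show that it sweeps out the whole range up to $1$, and then that the metric is never too close to round.

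\begin{lemma}\label{le:range}
For almost every solution, $\liminf x_3/s=1/3$ and $\limsup x_3/s=1$.
\end{lemma}

\begin{proof}
Fix a large integer $M$. By Corollary \ref{cor:normal}, there are infinitely many $n$ for which the continued fraction of $\bar u_n$ begins with $M,2,M$. Let $n\le m\le n+M$ and $u=u_m=\beta_m/\alpha_m$. Then $u$ is bounded, and bounded away from $1$ and $2$, in terms of $M$. The three eigenvalues of $P$ are therefore $s_m^{-C}$-separated during the $m$-th flight. Constants in $O(\sigma_m)$ may depend on $M$, and $o(1)$ refers to $n\to\infty$.

At each end of the flight, the first principal axis is negligibly close to an eigenvector of $P$. Its eigenvalue is close to $(\beta_m-\alpha_m)^2$ at the start and to $\beta_m^2$ at the end. By Lemma \ref{le:z}(ii), the corresponding position is $\sigma_m+O(1)$. Let $A_m$ and $B_m$ be the positions at $\tau_m^+$ of the eigenvalues near $\alpha_m^2$ and $\beta_m^2$. By Lemma \ref{le:z}(iii), they equal $x_2$ and $x_3$ in some order, up to $O(\log s_m)$. So both exceed $s_m^\theta/2$, which is much larger than $\sigma_m$.

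Put $t=\alpha_m^2(\tau-\tau_m^+)$. By Lemma \ref{le:z}(i) and \eqref{eq:rates}, the three positions during the flight are
\begin{equation}\label{eq:flight}
\big(ut,\quad A_m+u(u-1)t,\quad B_m-(u-1)t\big)+O(\sigma_m).
\end{equation}
The flight ends at $t=B_m/(u-1)+O(\sigma_m)$. The first two positions are then
\begin{equation}\label{eq:end}
\frac{uB_m}{u-1}+O(\sigma_m)\qquad\text{and}\qquad A_m+uB_m+O(\sigma_m).
\end{equation}
For $m=n$ we have $u\ge M$, and this gives $x_3/s\ge1-1/M-o(1)$ at the end of the flight. Since $x_1\ge-C$, the upper limit is $1$.

Let $m<n+M$. We claim that the two positions \eqref{eq:end} change by $O(\sigma_m)$ across the collision $[\tau_{m+1}^-,\tau_{m+1}^+]$. By \eqref{eq:flight}, $\sigma_{m+1}=O(\sigma_m)$. By Proposition \ref{pr:cycle}(ii), each $x_i$ changes by $O(\sigma_m)$ during the collision. If $x_3-x_2\le\sigma_m$ at some moment of it, the claim follows from Lemma \ref{le:z}(iii). Otherwise $Y_{23}$ is negligible throughout, and \eqref{eq:Pi} shows that $P_2$ and $P_3$ are constant up to negligible errors. At both ends, every principal axis is then close to an eigenvector. By Lemma \ref{le:z}(ii), the position of the eigenvalue near $P_i$ is at most $x_i+1$. The three positions add up to $s+O(\log s)$, so this position is $x_i+O(\log s)$. The claim follows again.

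Now put $\varrho_m=A_m/(u_mB_m)>0$. By \eqref{eq:end} and Proposition \ref{pr:cycle}(iv), up to a factor $1+o(1)$,
\[
\varrho_{m+1}=\varrho_m+1\quad(u_m>2),\qquad\varrho_{m+1}=\frac1{\varrho_m+1}\quad(u_m<2).
\]
The first rule is used $M-1$ times and then the second once. So $\varrho_{n+M}\le1/M+o(1)$, while $2<u_{n+M}\le2+1/M+o(1)$. Take $m=n+M$ and $t=B_m/3$ in \eqref{eq:flight}. All three positions equal $B_m\big(\frac23+O(1/M)+o(1)\big)$, with an absolute constant in $O(1/M)$. Lemma \ref{le:z}(iii) gives $x_3/s\le1/3+O(1/M)+o(1)$, and $M$ was arbitrary.
\end{proof}

\begin{lemma}\label{le:round}
For a typical solution, $x_3-x_1\ge s^{1/4}-C$.
\end{lemma}

\begin{proof}
The first constraint gives $\sum y_iP_i=2\big(V+F+\sum_{i<j}Y_{ij}^2\big)$. With \eqref{eq:Pi} and $|x_i|\le Cs$, we get
\[
\Big(\sum x_iP_i\Big)'\approx2(1-x_1)N_1^2+\sum_{i<j}Y_{ij}^2\Big(2-(x_i-x_j)\coth\frac{x_i-x_j}2\Big).
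\]
The last sum is nonpositive. Also $N_1^2\approx Q\le h^2/3\to0$, so eventually $x_1\ge1$. Hence $\sum x_iP_i\le C$.

If $x_3-x_1\le s^{1/4}$, then $x_1\ge s/4$. Since all $P_i$ are positive, this gives $|Y|\le Ch\le C/s$. By Theorem \ref{th:avoid}(iii), it happens on only finitely many integer slices. Between slices, the $x_i$ change by a bounded amount.
\end{proof}

\begin{theorem}\label{th:tilt}
For almost every solution and each of its fluids,
\begin{equation}\label{eq:W}
\log W=\frac{\max\{x_3-Ks,\,0\}}{2(1-K)}+O(\log s).
\end{equation}
If $K\le1/3$, then $W\to\infty$. If $K>1/3$, then $\liminf W=1$ and $\limsup W=\infty$.
\end{theorem}

\begin{proof}
On $\Sigma_k$, Theorem \ref{th:avoid}(ii) gives $k^{-4}e^{x_3/2}\le|J|\le Ce^{x_3/2}$. The velocity $v$ is parallel to $g^{-1}J$, so the term $J\times v$ in \eqref{eq:evol} does not change $|J|$. Thus $|d\log|J|/ds|\le C$, and $\log|J|=x_3/2+O(\log s)$ at all times. By \eqref{eq:U},
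\[
\log\big(|U|W^{-K}\big)=\tfrac12(x_3-Ks)+O(\log s),
\]
which implies \eqref{eq:W}.

If $K\le1/3$, then $x_3-Ks\ge(x_3-x_1)/3$, and Lemma \ref{le:round} gives $W\to\infty$. If $1/3<K<1$, Lemma \ref{le:range} provides a $c>0$ and arbitrarily late times at which $x_3-Ks\ge cs$, as well as times at which $x_3-Ks\le-cs$. Along the former $W\to\infty$, and along the latter $U\to0$.
\end{proof}

\begin{remark}
The threshold is $1/3$, not the $2/3$ suggested by Example \ref{ex:kasner}. The fluid responds to the accumulated contraction $x_3/s$, which can approach $1/3$ although the largest Kasner exponent cannot.
\end{remark}

\section{Examples}\label{sec:examples}
Let $T$ be the proper time remaining before the singularity. Since $s^{-24}\le h\le C$, we have $\log(1/T)=s/2+O(\log s)$. By \eqref{eq:W}, the blow-up exponent of a density is
\[
\chi=\frac{\log\rho}{\log(1/T)}=(1+K)\min\Big\{1,\ \frac{w}{(1-K)s}\Big\}+o(1).
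\]
By Lemma \ref{le:range}, the set of limit points of $w/s$ is $[0,2/3]$ for almost every solution.

\subsection{Dust and radiation}
Take two fluids, with $K=0$ and $K=1/3$. Both approach the speed of light. The limit points of $\chi$ fill $[0,2/3]$ for the dust and $[0,4/3]$ for the radiation. So both densities diverge, but neither is bounded below by a negative power of $T$.

\subsection{A stiffer fluid}
Add a third fluid with $K=1/2$. It is nearly at rest when $x_3/s$ is well below $1/2$, and ultrarelativistic when $x_3/s$ is well above $1/2$. Both situations recur forever, while the other two fluids remain ultrarelativistic. The limit points of its exponent $\chi$ fill $[0,3/2]$.

\section{Conclusion and future work}\label{sec:future}
The invariant flux keeps almost every tilted Bianchi IX solution away from the grazing states (Theorem \ref{th:avoid}). This makes the singularity vacuum dominated and local (Theorem \ref{th:matter}), and oscillatory (Theorem \ref{th:kasner}). The same flux yields the Gauss statistics (Corollary \ref{cor:normal}), and with them the dichotomy for the fluid velocity (Theorem \ref{th:tilt}).

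Three questions are not answered here.
\begin{itemize}
\item In Bianchi type VIII, the momenta $J_a$ move on non-compact quadrics instead of spheres. The polynomial bound on the flux then needs a new argument.
\item Collisionless matter with a smooth distribution function has infinitely many degrees of freedom, and we have no substitute for Proposition \ref{pr:flux}.
\item Theorem \ref{th:thin} excludes sets of dimension less than one. We have not shown that the law of $\bar u_1$ is absolutely continuous.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{Beguin} F. B\'eguin, Aperiodic oscillatory asymptotic behavior for some Bianchi spacetimes, \emph{Class. Quantum Grav.} 27 (2010), 185005.
\bibitem{BD} F. B\'eguin and T. Dutilleul, Chaotic dynamics of spatially homogeneous spacetimes, \emph{Comm. Math. Phys.} 399 (2023), 737--927.
\bibitem{BKL70} V. A. Belinskii, I. M. Khalatnikov and E. M. Lifshitz, Oscillatory approach to a singular point in the relativistic cosmology, \emph{Adv. Phys.} 19 (1970), 525--573.
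\bibitem{BKL71} V. A. Belinskii, E. M. Lifshitz and I. M. Khalatnikov, The oscillatory mode of approach to a singularity in homogeneous cosmological models with rotating axes, \emph{Sov. Phys. JETP} 33 (1971), 1061--1066.
\bibitem{Beyer} F. Beyer, The extremely-tilted fluid regime near asymptotically Kasner big bang singularities, arXiv:2602.19361.
\bibitem{Brehm} B. Brehm, Bianchi VIII and IX vacuum cosmologies: Almost every solution forms particle horizons and converges to the Mixmaster attractor, arXiv:1606.08058.
\bibitem{CB} W. Clark and A. Bloch, Invariant forms in hybrid and impact systems and a taming of Zeno, arXiv:2101.11128.
\bibitem{DHN} T. Damour, M. Henneaux and H. Nicolai, Cosmological billiards, \emph{Class. Quantum Grav.} 20 (2003), R145--R200.
\bibitem{FK} S. Fleischer and A. Knauf, Improbability of wandering orbits passing through a sequence of Poincar\'e surfaces of decreasing size, arXiv:1802.08566.
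\bibitem{Jantzen} R. T. Jantzen, Spatially homogeneous dynamics: a unified picture, arXiv:gr-qc/0102035.
\bibitem{KLKSS} I. M. Khalatnikov, E. M. Lifshitz, K. M. Khanin, L. N. Shchur and Ya. G. Sinai, On the stochasticity in relativistic cosmology, \emph{J. Stat. Phys.} 38 (1985), 97--114.
\bibitem{KPW} Y. Kifer, Y. Peres and B. Weiss, A dimension gap for continued fractions with independent digits, \emph{Israel J. Math.} 124 (2001), 61--76.
\bibitem{LU} P. Lappicy and C. Uggla, Oscillatory spacelike singularities: The Bianchi type VI$_{-1/9}$ vacuum models, arXiv:2410.10375.
\bibitem{LHWG} S. Liebscher, J. H\"arterich, K. Webster and M. Georgi, Ancient dynamics in Bianchi models: approach to periodic cycles, \emph{Comm. Math. Phys.} 305 (2011), 59--83.
\bibitem{LRT} S. Liebscher, A. D. Rendall and S. B. Tchapnda, Oscillatory singularities in Bianchi models with magnetic fields, \emph{Ann. Henri Poincar\'e} 14 (2013), 1043--1075.
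\bibitem{LW} X.-F. Lin and R. M. Wald, Proof of the closed-universe recollapse conjecture for general Bianchi type-IX cosmologies, \emph{Phys. Rev. D} 41 (1990), 2444--2448.
\bibitem{Misner} C. W. Misner, Mixmaster universe, \emph{Phys. Rev. Lett.} 22 (1969), 1071--1074.
\bibitem{RT} M. Reiterer and E. Trubowitz, The BKL conjectures for spatially homogeneous spacetimes, arXiv:1005.4908.
\bibitem{Ringstrom} H. Ringstr\"om, The Bianchi IX attractor, \emph{Ann. Henri Poincar\'e} 2 (2001), 405--500.
\bibitem{Ryan} M. P. Ryan, Qualitative cosmology: diagrammatic solutions for Bianchi type IX universes with expansion, rotation, and shear. II, \emph{Ann. Physics} 68 (1971), 541--555.
\bibitem{Saari} D. G. Saari, Improbability of collisions in Newtonian gravitational systems, \emph{Trans. Amer. Math. Soc.} 162 (1971), 267--271.
\bibitem{SU} P. Sandin and C. Uggla, Perfect fluids and generic spacelike singularities, \emph{Class. Quantum Grav.} 27 (2010), 025013.
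\bibitem{UEWE} C. Uggla, H. van Elst, J. Wainwright and G. F. R. Ellis, The past attractor in inhomogeneous cosmology, \emph{Phys. Rev. D} 68 (2003), 103502.
\end{thebibliography}

\end{document}
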